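# Existence of black holes on the Randall–Sundrum brane

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the nonlinear vacuum equations of the Randall–Sundrum II model have black hole solutions localized on the brane, in every bulk dimension at least five. There is one for each sufficiently small horizon radius and each sufficiently slow rotation, including the static case. The horizon is smooth and has compact sections, the curvature tends to that of anti-de Sitter space, and the brane is asymptotically Schwarzschild. We also compute the mass seen on the brane, and so recover the relation $G_4=G_5/\ell$ for exact solutions.

## 1. The problem and the result

A vacuum Randall–Sundrum II (RS2) spacetime is the double of an $(n+2)$-dimensional Lorentzian manifold with a timelike boundary, the brane, such that
$$\operatorname{Ric}(G)=-(n+1)\ell^{-2}G,\qquad \mathrm{II}_G=\ell^{-1}G\ \text{ on the brane}.\tag{1}$$
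Here $\mathrm{II}(X,Y)=\langle\nabla_X\nu,Y\rangle$, with $\nu$ the outward unit normal. The physical case is $n=3$. The ground state [RS] is
$$(\ell/z)^2(-dt^2+dx^2+dy^2),\qquad x\in\mathbb R^n,\quad y\ge0,\quad z=\ell+y .$$

Linearized gravity on this background looks four-dimensional from far away [RS, GT]. Bachelot [B] gave the rigorous linear wave theory, including the splitting into a massless graviton and a dispersing Kaluza–Klein tower. Whether the nonlinear theory contains black holes localized on the brane has been a central question about the model; see [M, §4.4].

**Previous results.**

- The explicit black string has unbounded curvature as $y\to\infty$. Chamblin, Hawking and Reall [CHR] conjectured that a localized solution exists instead.
- Exact localized solutions are known for $n=2$ [EHM].
- Kudoh, Tanaka and Nakamura [KTN] computed small static solutions numerically. Yoshino [Y], and later Kleihaus et al. [KKRS], argued from numerical evidence that even small ones do not exist.
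- Figueras and Wiseman [FW] gave strong numerical evidence for small and large static solutions; see also [ACPY]. Biggs and Santos [BS] did so for rotating solutions.

To my knowledge, no existence theorem was known for any $n\ge3$.

Write $r=|x|$, $\rho=(r^2+y^2)^{1/2}$ and $K=x^1\partial_2-x^2\partial_1$.

**Theorem.** Let $n\ge3$. There is $\zeta_0>0$ with the following property. Suppose that $r_0,\ell>0$ and $\Omega\in\mathbb R$ satisfy
$$\zeta:=(r_0/\ell)^{1/2}+r_0|\Omega|<\zeta_0 .$$
Then (1) has a smooth Lorentzian solution $G$ on $\mathbb R_t\times\{y\ge0,\ \rho>r_0\}$, invariant under $\partial_t$ and $K$, with these properties.

1. $G$ extends smoothly, up to and including the brane, to a bifurcate Killing horizon at $\rho=r_0$. Its generator is $\partial_t+\Omega K$ and its surface gravity is $(n-1)/(2r_0)$. The bifurcation surface is, within a factor $1+O(\zeta)$, a round hemisphere of radius $r_0$.
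2. As $\rho\to\infty$, uniformly in all directions,
$$(z/\ell)^2G=-dt^2+dx^2+dy^2+O(\rho^{9/4-n}).$$
The Weyl tensor of $G$, in the frame $(z/\ell)\partial_a$, is $O(z^2\rho^{1/4-n})$. In particular it tends to zero.
3. The metric induced on the brane is
$$-\Big(1-\frac{2m}{r^{n-2}}\Big)dt^2+\Big(1+\frac{2m}{(n-2)r^{n-2}}\Big)dx^2+O(r^{3/2-n}),$$
and the gradient of the remainder is $O(r^{1/2-n})$. As $\zeta\to0$,
$$m=\Big(\frac{n|S^n|}{4|S^{n-1}|}+o(1)\Big)\frac{r_0^{n-1}}{\ell}.$$
4. If $\Omega=0$, then $G$ is static and $O(n)$-invariant.

This disproves the nonexistence suggested in [Y, KKRS]. For $n=3$, part 3 reads $m\sim3\pi r_0^2/(8\ell)$. That is, $m\sim G_4M$, where $M=3\pi r_0^2/(8G_5)$ is the five-dimensional mass and $G_4=G_5/\ell$.

The theorem does not cover large black holes. It makes no claim about dynamical stability, or about extension through the Poincaré horizon $\rho=\infty$.

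**Method.** We glue half of a Schwarzschild–Tangherlini black hole to the brane. Small black holes have recently been glued into static backgrounds with positive cosmological constant [LR, Mc]. Here there are two further difficulties.

First, the massless graviton leaves the linearized operator without a spectral gap. We choose a gauge in which the far-field system is triangular and the quadratic terms decay fast enough.

Second, the sign of the brane tension defeats the maximum principle normally used to show that a gauge-fixed solution is Einstein [FW]. We use a Hardy inequality instead, which suffices because $4n<(n+1)^2$.

The gauge combines DeTurck's trick with the condition $\Delta_G\log z=\mathrm{const}$ of Fefferman and Graham [FG]. The form of the boundary conditions follows [FLW]. The use of complex Riemannian metrics to produce rotation follows an idea of Chruściel, Delay and Klinger [CDK].

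## 2. An elliptic boundary value problem

Scale so that $r_0=1$, and put $\varepsilon=1/\ell$. Until §8, constants are independent of $\ell$ and $\Omega$ unless stated otherwise. We work in Riemannian signature until §7.

### 2.1 The background

The Tangherlini metric is
$$g_0=N^2d\tau^2+N^{-2}d\rho^2+\rho^2g_S,\qquad N^2=1-\rho^{1-n}.$$
Here $g_S$ is the round metric on $S^n$, and $\tau$ has period $2\pi/\kappa$ with $\kappa=(n-1)/2$. This is a smooth Ricci-flat metric on $\widetilde M=\mathbb D\times S^n$, where the open disc $\mathbb D$ has the coordinate $Ne^{i\kappa\tau}$.

Let $(x,y)\in\mathbb R^{n+1}$ be $\rho$ times the point of $S^n$, and let $M=\{y\ge0\}$. On $\{\rho>1\}$ we use the Cartesian coordinates $(\tau,x,y)$. Indices $i,j$ refer to $x$, Greek indices to $(\tau,x)$, and $a,b,c$ to all coordinates.

Fix a smooth cutoff $\chi$, equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$, and put $\chi_R=\chi(\rho/R)$. Let $\bar g$ be $g_0$ with $N^2$ replaced by $1-\chi_\ell\rho^{1-n}$. It is invariant under $y\mapsto-y$, and it is Euclidean for $\rho\ge2\ell$.

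### 2.2 The equations

For $G=(\ell/z)^2g$, the conformal change formulas turn (1) into
$$E:=Q+z^{-1}b\,g=0,\qquad \mathrm{II}_g=\varepsilon(1-|\nabla y|)\,g,\tag{2}$$
where
$$Q=\operatorname{Ric}(g)+nz^{-1}\nabla^2z,\qquad b=\Delta z-(n+1)z^{-1}(|\nabla z|^2-1).$$
For every $g$, the Bianchi identity of $G$ reads
$$\operatorname{div}E-\tfrac12d\operatorname{tr}E-nz^{-1}E(\nabla z,\cdot)=0.\tag{3}$$

Define a vector field and a gauge-fixed operator by
$$W^a=g^{bc}(\Gamma^a_{bc}-\bar\Gamma^a_{bc})+z^{-1}\Big[n(\nabla^gy-\nabla^{\bar g}y)+(|dy|_g^2-|dy|_{\bar g}^2)\nabla^{\bar g}y\Big]^a,$$
$$\mathcal F[g,\bar g]=-2E+\mathcal L_Wg-2z^{-1}W(z)\,g .$$
The principal part of $\mathcal F$ is $g^{bc}\partial_b\partial_c\,g$. Where $\bar g$ is Euclidean, $W(z)=-b$ identically, so $\mathcal F=-2Q+\mathcal L_Wg$ there.

Write $g=\bar g+h$ and $A=g_{yy}^{1/2}$. On $y=0$ we impose
$$h_{y\mu}=0,\tag{4}$$
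$$\partial_yg_{\mu\nu}+2\varepsilon(A-1)g_{\mu\nu}=0,\qquad \partial_yg_{yy}-2(n+1)\varepsilon A^3(A-1)=0.\tag{5}$$
Denote the left sides of (5) by $\mathcal B(h)$, so that $\mathcal B(0)=0$. On the boundary, $\partial_y$ is the inward unit normal of $\bar g$. Given (4), the derivatives in (5) are the corresponding components of $\bar\nabla_{\partial_y}h$. So these conditions also make sense at $\rho=1$.

By (4), $\mathrm{II}_g=-\frac1{2A}\partial_yg_{\mu\nu}$ and $|\nabla y|=A^{-1}$. Thus the first condition in (5) is the boundary condition in (2). The two conditions together give
$$W(z)=\tfrac12A^{-4}\partial_yg_{yy}+(n+1)\varepsilon A^{-2}(A-1)+(n+1)\varepsilon(A^{-2}-1)=0\quad\text{on }\partial M.\tag{6}$$

### 2.3 Rotation

Let $\psi(\rho)$ be smooth and nondecreasing, equal to $0$ for $\rho\le2$ and to $1$ for $\rho\ge3$. For $\alpha\in\mathbb C$, put
$$T=I+\alpha\,\psi\,K\otimes d\tau,\qquad T^*g=g(T\cdot,T\cdot).$$
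For complex tensors $h$ invariant under $\partial_\tau$ and $K$, define $\mathcal F_\alpha(h)$ by
$$T^*\mathcal F_\alpha(h)=\mathcal F[T^*g,T^*\bar g].$$
This is polynomial in $\alpha$, since $T^{-1}=I-\alpha\psi K\otimes d\tau$.

For real $\alpha$ and $\rho\ge3$, $T^*$ acts on invariant tensors as the pullback by the local diffeomorphism $(\tau,p)\mapsto(\tau,e^{\alpha\tau K}p)$. This map preserves $y$ and $\rho$. Hence, first for real and then for all $\alpha$,
$$\mathcal F_\alpha(h)=\mathcal F_0(h)\quad\text{outside }\{2\le\rho\le3\}.\tag{7}$$
On $\partial M$, the map $T$ fixes $\partial_y$, preserves the tangent space, and satisfies $\partial_yT=0$. Also $T^*\bar g$ is invariant under $y\mapsto -y$. So (4)–(6) pass from $(g,\bar g)$ to $(T^*g,T^*\bar g)$.

We will solve $\mathcal F_\alpha(h)=0$, $\mathcal B(h)=0$ for small $\zeta:=\varepsilon^{1/2}+|\alpha|$, and finally take $\alpha=-i\Omega$.

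### 2.4 Function spaces

From now on, all tensors are invariant under $\partial_\tau$ and under $x\mapsto-x$. Invariance under $K$ is imposed only in the nonlinear step.

Let $\lambda=\min(\rho,z)$. We write $u=O_k(w)$ if, for every point $p$, the scale-invariant $C^{k,1/2}$ norm of $u$ on the ball of radius $\lambda(p)/10$ about $p$ is at most $Cw(p)$. The least such $C$ is the corresponding norm. We use Cartesian components for $\rho\ge2$ and a fixed atlas for $\rho\le3$.

Set
$$a=n-\tfrac32,\qquad \gamma=n-2-\tfrac18,\qquad \delta=n-2-\tfrac14,\qquad 
w_s=\begin{cases}\rho^{-a},&\rho\le\ell,\\ \ell^{-a}(\rho/\ell)^{-s},&\rho\ge\ell.\end{cases}$$
Note that $w_\delta^2\le w_\gamma$.

The Banach space $\mathcal X$ consists of the symmetric tensors that satisfy (4) and
$$h=O(w_\delta),\qquad \bar\nabla h=O(\rho^{-1}w_\delta),\qquad \bar\nabla^2h=O_1(\rho^{-2}w_\delta),$$
$$\partial_yh=O(\lambda\rho^{-2}w_\delta),\qquad h_{yc}=O(\lambda^2\rho^{-2}w_\delta)\qquad(\rho\ge2).\tag{8}$$
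For $\rho\le2\ell$, these conditions amount to $h=O_3(\rho^{-a})$.

The space $\mathcal Y$ consists of pairs $(f,\beta)$ of interior and boundary data with
$$f=O_1(\rho^{-2}w_\gamma),\qquad \beta=O_2(\lambda\rho^{-2}w_\gamma).$$

Let $\mathsf L$ be the linearization of $(\mathcal F_0,\mathcal B)$ at $h=0$. It has two models: $\mathsf L_{\rm in}$, obtained by setting $\varepsilon=0$, and $\mathsf L_{\rm out}$, obtained by replacing $\bar g$ with the Euclidean metric.

## 3. The model at the horizon

In this section $\lambda=\rho$ and the metric is $g_0$. The interior part of $\mathsf L_{\rm in}$ is the Lichnerowicz operator $\Delta h+\operatorname{Rm}*h$. Its boundary part consists of the $\mu\nu$ and $yy$ components of $\nabla_{\partial_y}h$.

The next lemma is a linearized uniqueness statement; compare [Ko]. We prove the form that we need.

**Lemma 1.** If $h=O_3(\rho^{-a})$ satisfies (4) and $\mathsf L_{\rm in}h=0$, then $h=0$.

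*Proof.* Reflection in $y=0$ gives a $C^1$ weak solution on $\widetilde M$, which is therefore smooth. It is invariant under the antipodal map of $S^n$.

The form $\operatorname{div}h-\frac12d\operatorname{tr}h$ is annihilated by the rough Laplacian and decays. By the maximum principle it vanishes. Thus $h$ solves the linearized equation $\operatorname{Ric}'(h)=0$.

We show that $h$ is a Lie derivative of $g_0$, treating separately its odd and even parts under $\tau\mapsto-\tau$.

*The odd part* has the form $2N^2d\tau\,\xi$. Here $\xi$ is a one-form on the slice $\Sigma=\{\tau=0\}$, smooth in $N^2$ and in the point of $S^n$. Its equation is $\operatorname{div}_\Sigma(N^3d\xi)=0$.

Pair this equation with $\xi$ and integrate. The boundary term at radius $\rho$ is $O(\rho^{n-1-2a})$, which tends to zero. So $d\xi=0$ and $\xi=d\varphi$. The odd part is therefore $\mathcal L_{\varphi\partial_\tau}g_0$.

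*The even part* is a linearized static metric $N^2d\tau^2+g_\Sigma$. Following Agostiniani and Mazzieri [AM], set
$$\tilde g=(1-N^2)^{2/(n-1)}g_\Sigma,\qquad u=\frac1{n-1}\log\frac{1+N}{1-N},\qquad c(u)=(n-1)\coth((n-1)u).$$
In terms of $\tilde g$, the static vacuum equations are
$$\Delta u=0,\qquad \operatorname{Ric}-c(u)\nabla^2u+(n-1)\big(du^2-|du|^2\tilde g\big)=0.\tag{9}$$
The background is the half-cylinder $\tilde g=du^2+g_S$, $u\ge0$.

By (9) and Bochner's formula,
$$\Delta|du|^2-c\langle du,d|du|^2\rangle=2|\nabla^2u|^2 .$$
So the variation $q$ of $|du|^2_{\tilde g}$ solves $q_{uu}-cq_u+\Delta_Sq=0$. Moreover,
$$|du|^2_{\tilde g}=\kappa^{-2}(1-N^2)^{-2n/(n-1)}|dN|^2_{g_\Sigma}.$$
Smoothness at the centre of the disc forces $|dN|=\kappa$ there, so $q=0$ at $u=0$. At infinity, $q=O(\rho^{n-1-a})$. The function $\cosh((n-1)u)\sim2\rho^{n-1}$ is a positive solution of the same equation. Comparison with its small multiples gives $q=0$.

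The variation of $u$ is odd, and that of $\tilde g$ is invariant, under $u\mapsto-u$. Vector fields invariant under this reflection lift smoothly to $\widetilde M$.

Subtract the Lie derivative along such a field, proportional to $\partial_u$, to remove the variation of $u$. Then remove the mixed components of the variation of $\tilde g$ with a field tangent to the spheres, found by integrating from $u=0$. Since $q=0$, what remains is a family $k(u)$ of tensors on $S^n$. Equations (9) become
$$\operatorname{tr}k'=0,\qquad \operatorname{div}k'=0,\qquad k''+ck'=2\mathcal Rk,\qquad \mathcal R:=\operatorname{Ric}'_{g_S}-(n-1).$$

Decompose $k=k_{TT}+\mathcal L_Yg_S+\varphi g_S$, with $k_{TT}$ transverse and traceless. Since $k'$ is transverse and traceless, $Y$ and $\varphi$ can be chosen independent of $u$. The trace of the last equation gives $\Delta_S\varphi+n\varphi=0$. Hence $\varphi g_S=-\nabla^2\varphi$ is a Lie derivative.

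On transverse traceless tensors, $2\mathcal R=\nabla^*\nabla+2>0$. So $F=\|k_{TT}\|_{L^2(S^n)}^2$ satisfies $(\sinh((n-1)u)F')'\ge0$, and $F$ is nondecreasing. Neither the gauge changes nor the variation of the conformal factor affect $k_{TT}$, so $F=O(\rho^{-2a})$. Therefore $k_{TT}=0$.

*Conclusion.* We have $h=\mathcal L_Xg_0$, with $X$ smooth and invariant under $\partial_\tau$. After averaging, $X$ is also antipodally invariant.

Integrate the identity $\nabla\nabla X=\operatorname{Rm}*X+\nabla h*1$ along rays, using $\operatorname{Rm}=O(\rho^{-1-n})$. This gives first $X=O(\rho)$, and then $\partial X=\Lambda+O(\rho^{-a})$ for a constant skew matrix $\Lambda$. Since $a>1$, $X$ is a rotation of $\mathbb R^{n+1}$, plus a constant field, plus $o(1)$. By antipodal invariance, the constant field is a multiple of $\partial_\tau$.

After subtracting Killing fields of $g_0$, we may thus assume $X\to0$. The condition $\operatorname{div}h=\frac12d\operatorname{tr}h$ says that $\Delta X=0$. The maximum principle gives $X=0$. ∎

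**Proposition 2.** $\mathsf L_{\rm in}$ is an isomorphism from $\{h=O_3(\rho^{-a})\text{ satisfying (4)}\}$ onto $O_1(\rho^{-2-a})\times O_2(\rho^{-1-a})$.

*Proof.* First omit the curvature term. Since $0<a<n-1$, integration gives a smooth radial function $\phi\asymp\rho^{-a}$ with $-\Delta\phi=\rho^{-2-a}$. For small $c>0$, the function $\Phi=\phi\,(1-cy/\rho)$ satisfies $-\Delta\Phi\gtrsim\rho^{-2-a}$, and $-\partial_y\Phi\gtrsim\rho^{-1-a}$ on $\partial M$.

Solve the problem on $\{\rho\le R\}$ by Lax–Milgram, with $h=0$ at $\rho=R$. Kato's inequality gives, weakly, $-\Delta|h|\le|f|$ and $-\partial_y|h|\le|\beta|$. Hence $|h|\le C\Phi$, uniformly in $R$. Schauder estimates and the limit $R\to\infty$ give a solution, which is unique by the maximum principle.

The curvature term is a compact perturbation. So $\mathsf L_{\rm in}$ has index zero, and Lemma 1 applies. ∎

## 4. The far-field model

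In this section we rescale to $\ell=1$ and work on the whole half-space $y\ge0$. Put
$$P=(r^2+z^2)^{1/2},\qquad L_k=\Delta-\frac kz\partial_y,$$
and use the local scale $z$ in the notation $O_k$.

Linearizing $-2Q+\mathcal L_Wg$ at the Euclidean metric gives
$$L_nh_{ab}+\frac nz(\partial_ah_{by}+\partial_bh_{ay})-\partial_a\Big(\frac{c_bh_{by}}z\Big)-\partial_b\Big(\frac{c_ah_{ay}}z\Big),$$
with $c_\mu=n$, $c_y=n+1$ and no summation. So $\mathsf L_{\rm out}h=(f,\beta)$, together with (4), is the following triangular system. The right column holds on $y=0$.
$$\begin{aligned}
z^2L_{n-2}(z^{-2}h_{yy})&=f_{yy},&\partial_yh_{yy}-(n+1)h_{yy}&=\beta_{yy},\\
zL_{n-2}(z^{-1}h_{y\mu})&=f_{y\mu}+z^{-1}\partial_\mu h_{yy},\qquad&h_{y\mu}&=0,\\
L_nh_{\mu\nu}&=f_{\mu\nu},&\partial_yh_{\mu\nu}+h_{yy}\delta_{\mu\nu}&=\beta_{\mu\nu}.
\end{aligned}\tag{10}$$
For $v=z^{-2}h_{yy}$, the first boundary operator is $\partial_yv-(n-1)v$.

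**Lemma 3.** For locally Hölder data, each of the following problems has a unique solution that tends to zero at infinity.

(a) Let $0<p<n-1$ and $p<q<n+p$. Suppose $|F|\le z^{p-2}P^{-q}$ and $|\beta|\le P^{-q}$. Consider $L_{n-2}v=F$, with either $v=\beta$ or $\partial_yv-(n-1)v=\beta$ on the boundary. The solution satisfies $|v|\le Cz^pP^{-q}$.

(b) Let $0<s<n-2$ and $|F|,|\beta|\le P^{-2-s}$. Consider $L_nv=F$, with $\partial_yv=\beta$ on the boundary. The solution satisfies $|v|\le CP^{-s}$.

*Proof.* By exhaustion and the maximum principle, it suffices to give barriers.

(a) Direct calculation gives
$$-L_{n-2}(z^pP^{-q})=p(n-1-p)z^{p-2}P^{-q}+q(2p+1-q)z^pP^{-q-2}.$$
Choose $p'$ with $\max(p,q-p-1)<p'<n-1$. For the exponents $(p',q+p'-p)$, both coefficients on the right are positive.

Put $t=z/P\in(0,1]$ and $\Psi=z^pP^{-q}(1+Bt^{p'-p})$. Then, with positive constants $c_1,c_2,C_1$ and for large $B$,
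$$-L_{n-2}\Psi\ge z^{p-2}P^{-q}\big(c_1-C_1t^2+Bc_2t^{p'-p}\big)\ge\tfrac12c_1z^{p-2}P^{-q}.$$
On the boundary, $\Psi\ge P^{-q}$ and $(n-1)\Psi-\partial_y\Psi\ge(n-1-p')\Psi$.

(b) Take $\Psi=(r^2+cz^2)^{-s/2}$ with $c>0$ small. Then
$$-L_n\Psi\ge s\big(n-2-s-(n-1)c\big)(r^2+cz^2)^{-s/2-1},$$
and $-\partial_y\Psi\gtrsim P^{-2-s}$ on the boundary. ∎

**Proposition 4.** For $f=O_1(P^{-2-\gamma})$ and $\beta=O_2(P^{-2-\gamma})$, system (10) has a solution, depending linearly and boundedly on the data, with
$$h=O(P^{-\delta}),\qquad\partial h=O(P^{-1-\delta}),\qquad\partial^2h=O_1(P^{-2-\delta}),$$
$$\partial_yh=O(zP^{-2-\delta}),\qquad h_{yc}=O(z^2P^{-2-\delta}).$$

*Proof.* Let $\eta=1/24$, so that $\delta=\gamma-3\eta$. After each use of Lemma 3, we apply Schauder estimates at scale $z$.

Lemma 3(a) with $(p,q)=(\eta,2+\gamma)$ gives $h_{yy}=O_3(z^2P^{-2-\gamma+\eta})$. With $(p,q)=(1,2+\gamma-\eta)$, it then gives the same bound for $h_{y\mu}$. These components satisfy all the required estimates.

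For $u=h_{\mu\nu}$, Lemma 3(b) gives $u=O_3(P^{-\gamma+\eta})$. It remains to improve the derivative estimates for $u$.

The function $v=z^{-1}\partial_yu$ tends to zero. It solves $L_{n-2}v=z^{-1}\partial_yf_{\mu\nu}$, with Dirichlet data $O(P^{-2-\gamma+\eta})$. Apply Lemma 3(a) with $(p,q)=(\eta,2+\gamma-\eta)$. With $s=\gamma-2\eta$, it gives
$$\partial_yu=O_2(zP^{-2-s}),\qquad\text{and hence}\qquad \Delta_xu=O(P^{-2-s}).$$

Fix a point. In its slice $y=\mathrm{const}$, apply the interior $C^{1,1-\eta}$ estimate for $\Delta_x$ on the ball of radius $P/2$. We obtain
$$|\partial_xu|\lesssim P^{-1-s},\qquad[\partial_xu]_{C^{0,1-\eta}}\lesssim P^{-2-s+\eta}.$$
Combined with the bound on $\partial_yu$, this shows that on the ball of radius $z/2$ about the point, $u$ differs from an affine function of $x$ by $O(z^2P^{-2-\delta})$. Such affine functions are annihilated by $L_n$ and by $\partial_y$. The Schauder estimate for the difference gives $\partial^2u=O_1(P^{-2-\delta})$. ∎

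## 5. Solving the gauge-fixed problem

**Proposition 5.** For large $\ell$, there is a real linear map $\mathcal S:\mathcal Y\to\mathcal X$ with $\mathsf L\mathcal S=I$, bounded uniformly in $\ell$. It commutes with $O(n)$ and with $\sigma:\tau\mapsto-\tau$.

*Proof.* On $\rho\le2\ell$, compare the operators after rescaling to the local scale $\rho$. There $z^{-1}\le\varepsilon$, and $\bar g-g_0=O(\rho^{1-n})$ is supported in $\rho\ge\ell$. Therefore:

- the coefficients of $\mathsf L-\mathsf L_{\rm in}$ are $O(\varepsilon\rho)$ on $\rho\le2\ell$;
- the coefficients of $\mathsf L-\mathsf L_{\rm out}$ are $O(\rho^{1-n})$ on $2\le\rho\le2\ell$, and vanish for $\rho\ge2\ell$.

The same bounds hold for their scaled derivatives.

Let $\|F\|_{\mathcal Y}=1$. Put
$$h_1=\chi_\ell\,\mathsf L_{\rm in}^{-1}(\chi_\ell F),\qquad F_1=F-\mathsf Lh_1.$$
Then $\|h_1\|_{\mathcal X}+\|F_1\|_{\mathcal Y}\le C$. For $4/\ell\le\theta\le1/4$, the first comparison gives $\|\chi_{\theta\ell}F_1\|_{\mathcal Y}\le C\theta$. Fix $\theta$ so that this is at most $1/4$.

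The remainder $F_2=(1-\chi_{\theta\ell})F_1$ is supported in $\rho\ge\theta\ell$. After rescaling by $\ell$, its norm in Proposition 4 is at most $C_\theta\ell^{-a}$. We obtain $\tilde h$ with $\mathsf L_{\rm out}\tilde h=F_2$. It satisfies the bounds defining $\mathcal X$ on $\rho\ge\ell$, and $\tilde h=O_3(\ell^{-a})$ on $2\le\rho\le2\ell$, with constants $C_\theta$.

Put $h_2=(1-\chi_2)\tilde h$. The second comparison gives
$$\|h_2\|_{\mathcal X}\le C_\theta,\qquad\|\mathsf Lh_2-F_2\|_{\mathcal Y}\le C_\theta\ell^{-a}.$$

For large $\ell$, the map $F\mapsto h_1+h_2$ is thus a right inverse up to an error of norm at most $1/2$ on $\mathcal Y$. A Neumann series removes the error. Averaging over the compact group generated by $O(n)$ and $\sigma$ gives equivariance. ∎

On $K$-invariant tensors, let
$$\mathcal N_\alpha(h)=(\mathcal F_\alpha(h),\mathcal B(h))-\mathsf Lh.$$

**Lemma 6.** For $|\alpha|$ and $\|h\|_{\mathcal X}$ below a fixed constant, $\mathcal N_\alpha(h)$ is a holomorphic function of $(\alpha,h)$ with values in $\mathcal Y$. It satisfies
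$$\|\mathcal N_\alpha(0)\|\le C\zeta,\qquad\|\mathcal N_\alpha(h)-\mathcal N_\alpha(h')\|\le C\big(|\alpha|+\|h\|+\|h'\|\big)\|h-h'\|.$$

*Proof.* By (7), the dependence on $\alpha$ is confined to a fixed compact set, and it contributes the terms in $|\alpha|$. So take $\alpha=0$.

The tensor $\mathcal F_0(0)=-2E(\bar g)$ is supported in $\rho\le2\ell$. There we have
$$\operatorname{Ric}(\bar g)=O_1(\varepsilon\rho^{-n}),\qquad\bar\nabla^2y=O_1(\rho^{-n}),\qquad|dy|^2_{\bar g}-1=O_1(\rho^{1-n}).$$
So $\mathcal F_0(0)=O_1(\varepsilon\rho^{-n})=O_1(\varepsilon^{1/2}\rho^{-2-a})$.

For $\rho\le2\ell$, the quantity $\rho^2\mathcal F_0(h)$ is a uniformly analytic function of $(h,\rho\bar\nabla h,\rho^2\bar\nabla^2h)$. Its quadratic remainder is therefore $O_1(\rho^{-2}w_\delta^2)$.

For $\rho\ge2\ell$, we use the identities $\nabla^2_{ab}z=-\Gamma^y_{ab}$ and $g^{ay}-\delta^{ay}=-g^{ac}h_{cy}$. They show that $Q$, $E$ and $\mathcal F_0$ are linear combinations, with coefficients analytic in $h$, of
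$$\partial^2h,\quad z^{-1}\partial_yh,\quad z^{-1}\partial h_{yc},\quad z^{-2}h_{yc},\qquad\partial h\,\partial h,\quad z^{-1}h_{yc}\,\partial h.\tag{11}$$
By (8) and interpolation at scale $\lambda$, the first four are $O_1(\rho^{-2}w_\delta)$ and the last two are $O_1(\rho^{-2}w_\delta^2)$. So the quadratic remainder is again $O_1(\rho^{-2}w_\delta^2)$.

The quadratic remainder in (5) has the form $\varepsilon h_{yy}\cdot O(h)$, which is $O_2(\lambda\rho^{-2}w_\delta^2)$.

Since $w_\delta^2\le w_\gamma$, all these remainders lie in $\mathcal Y$. Differences are estimated in the same way. ∎

For small $\zeta$, the map $F\mapsto-\mathcal N_\alpha(\mathcal SF)$ is a contraction on a fixed small ball of $K$-invariant elements of $\mathcal Y$. Its fixed point gives $h_\alpha=\mathcal SF$ with
$$\mathcal F_\alpha(h_\alpha)=0,\qquad\mathcal B(h_\alpha)=0,\qquad\|h_\alpha\|_{\mathcal X}\le C\zeta.$$
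The iterates starting from $0$ converge uniformly. So $h_\alpha$ is holomorphic in $\alpha$, and
$$h_{\bar\alpha}=\overline{h_\alpha},\qquad\sigma^*h_\alpha=h_{-\alpha},\qquad h_0\text{ is }O(n)\text{-invariant}.\tag{12}$$
The system has a scalar, strongly elliptic principal part, with a Dirichlet or Neumann condition for each component. By elliptic regularity, $h_\alpha$ is smooth on $M$ up to the boundary.

## 6. The solution is Einstein

**Proposition 7.** For small $\zeta$, the field $W$ of the pair $(T^*(\bar g+h_\alpha),T^*\bar g)$ vanishes. Hence $T^*(\bar g+h_\alpha)$ solves (2).

*Proof.* $W$ is holomorphic in $\alpha$, so we may assume that $\alpha$ is real. In this proof, $g$ denotes the Riemannian metric $T^*(\bar g+h_\alpha)$, and $d\mu=(\ell/z)^n\,d\mathrm{vol}_g$.

*The equation for $W$.* We have $E=\frac12\mathcal L_Wg-z^{-1}W(z)g$. Substitute this in (3). The terms in $d(W(z))$ cancel, leaving
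$$\Delta W-\frac nz\nabla_{\nabla z}W+Q(W)+\frac n{z^2}W(z)\nabla z=0.\tag{13}$$

By (6), $W$ is tangent to $\partial M$. Since $\mathrm{II}_G=\varepsilon G$, the Codazzi equation gives $E(\nu,X)=0$ for tangent $X$. Thus $(\mathcal L_Wg)(\nu,W)=0$, which means
$$\langle\nabla_\nu W,W\rangle=\mathrm{II}_g(W,W).$$

Put $U=\chi_RW$ and $\omega=U(z)$, and set
$$D^2=\int|\nabla U|^2d\mu,\qquad I^2=\int z^{-2}\omega^2\,d\mu .$$
Pairing (13) with $\chi_R^2W$ gives
$$D^2=nI^2+\int Q(U,U)\,d\mu+\int_{\partial M}\mathrm{II}_g(U,U)+\int|d\chi_R|^2|W|^2d\mu.\tag{14}$$
For fixed $\ell$, we have $W=O(\rho^{-1-\delta})$. So the last term is $O(R^{n-4-2\delta})$, which tends to zero as $R\to\infty$.

*Small terms.* On $\rho\ge3$, the metric $g$ is locally isometric to $\bar g+h_\alpha$ by maps preserving $y$ and $\rho$. By (8),
$$\nabla^2z=O(\lambda\rho^{-2}w_\delta),\qquad|\nabla z|^2-1=O(\lambda^2\rho^{-2}w_\delta).$$
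Also $(\lambda/z)w_\delta\le\varepsilon$. Together with the estimates in the proof of Lemma 6, this gives
$$|Q|+z^{-1}\big(|\nabla^2z|+|b|\big)\le C\zeta\rho^{-2},\qquad z^{-1}\big||\nabla z|^2-1\big|\le C\zeta\rho^{-1},\qquad|\mathrm{II}_g|\le C\zeta\lambda\rho^{-2}.\tag{15}$$

We claim that, uniformly in $\ell$,
$$\int\rho^{-2}|U|^2d\mu+\int_{\partial M}\lambda\rho^{-2}|U|^2\le CD^2.\tag{16}$$
Let $v=|U|$. This function is $K$-invariant and $\det T=1$. So the twist $T$ affects neither $|dv|$ nor the volume, and on $\rho\ge2$ we may use the Euclidean metric.

The field $z^{-n}\psi\rho^{-2}x^i\partial_i$ is tangent to the boundary, and its Euclidean divergence is at least $(n-2)\psi z^{-n}\rho^{-2}$. Integrating against $v^2$ gives $\int\psi\rho^{-2}v^2d\mu\le C\int|dv|^2d\mu$. The Poincaré inequality on $\{\rho\le4\}$ removes the factor $\psi$.

The boundary term is then bounded by the trace inequality on normal segments of length comparable to $\lambda$, along which $z\asymp\ell$. Since $|dv|\le|\nabla U|$, this proves (16).

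By (14)–(16),
$$D^2\le nI^2+C\zeta D^2+o(1)\qquad(R\to\infty).\tag{17}$$

*The term $nI^2$.* The definition of $b$ gives
$$\operatorname{div}(z^{-n-1}\nabla z)=z^{-n-1}b-(n+1)z^{-n-2}.$$
Multiply by $\omega^2$, which vanishes on $\partial M$, and integrate:
$$(n+1)I^2=\int z^{-1}b\,\omega^2d\mu+2\int z^{-1}\omega\,\big(\langle\nabla_{\nabla z}U,\nabla z\rangle+\nabla^2z(\nabla z,U)\big)\,d\mu .$$
By (15) and (16), the right side is at most $2ID+C\zeta D^2$. Hence
$$I^2\le\Big(\frac4{(n+1)^2}+C\zeta\Big)D^2.$$

Since $4n<(n+1)^2$, inequality (17) forces $D\to0$ as $R\to\infty$, provided $\zeta$ is small. By (16), $W=0$. ∎

## 7. The Lorentzian black hole

Take $\alpha=-i\Omega$, and write $g=\bar g+h_\alpha$ again. By (12), $\sigma^*g$ is the complex conjugate of $g$. So the components of $g$ with exactly one index $\tau$ are imaginary, and the others are real.

The substitution $d\tau=i\,dt$ therefore turns $g$ into a real tensor $\mathfrak g$ on $\mathbb R_t\times\{y\ge0,\rho>1\}$. It is Lorentzian, because $h_\alpha$ is small in a $\bar g$-orthonormal frame. The same substitution turns $T$ into the real map $I+\Omega\psi K\otimes dt$.

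For $\tau$-independent tensors, equations (2) are covariant under this constant linear substitution. Thus $G'=(\ell/z)^2T^*\mathfrak g$ solves (1).

Let $G$ be the pushforward of $G'$ by $(t,p)\mapsto(t,e^{\Omega tK}p)$. This map sends $\partial_t$ to $\partial_t+\Omega K$. The metric $G$ is invariant under $\partial_t$ and $K$, and it equals $(\ell/z)^2\mathfrak g$ for $\rho\ge3$.

Part 2 of the theorem now follows from $h_\alpha\in\mathcal X$ and the conformal invariance of the Weyl tensor. Part 4 follows from (12).

For part 1, work near $\rho=1$, where $T=I$. Put
$$X_1+iX_2=Ne^{i\kappa\tau},\qquad s=N^2,\qquad\vartheta=X_1dX_2-X_2dX_1,$$
and let $p^B$ be local coordinates on the hemisphere. By the equivariant form of Whitney's theorem on even functions, the smooth $\partial_\tau$-invariant tensor $g$ is a combination of
$$dX_1^2+dX_2^2,\quad ds^2,\quad ds\,dp^B,\quad dp^Bdp^C,\quad\vartheta\,ds,\quad\vartheta\,dp^B,$$
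with coefficients smooth in $(s,p)$. The coefficients of the last two types are imaginary, and the others are real.

Introduce the Kruskal coordinates $Z_0=N\sinh\kappa t$ and $Z_1=N\cosh\kappa t$. The substitution $d\tau=i\,dt$ gives
$$s=Z_1^2-Z_0^2,\qquad dX_1^2+dX_2^2=dZ_1^2-dZ_0^2,\qquad\vartheta=i(Z_1dZ_0-Z_0dZ_1).$$
So $G'$ is a real tensor that is smooth up to $Z_1=|Z_0|$.

At $Z=0$ it is Lorentzian, and it restricts to $(1+O(\zeta))g_S$ on the hemisphere. Boost invariance then gives the Lorentzian signature along all of $s=0$. Finally, $\partial_t=\kappa(Z_1\partial_{Z_0}+Z_0\partial_{Z_1})$ generates a bifurcate Killing horizon of $G'$ with surface gravity $\kappa$. This proves part 1.

## 8. The field on the brane

### 8.1 The expansion

In this subsection, constants may depend on $\ell$. Write $h=h_\alpha$. By (11), for large $\rho$ we have
$$\mathsf L_{\rm out}h=O(\rho^{-2-2\delta})=O(\rho^{-n-1/2}).$$
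Cut $h$ off to this region, and apply Lemma 3(a) to $z^{-2}h_{yy}$ with $(p,q)=(\frac34,n+\frac12)$. On the brane it gives $h_{yy}=O(r^{-n-1/2})$. By (5), also $\partial_yh_{\mu\nu}=O(r^{-n-1/2})$ there.

Now project onto the massless graviton of [B], by setting
$$\hat h_{\mu\nu}(x)=\frac{n-1}\ell\int_0^\infty(\ell/z)^nh_{\mu\nu}(x,y)\,dy .$$
We have $z^{-n}L_nu=z^{-n}\Delta_xu+\partial_y(z^{-n}\partial_yu)$, so $\Delta_x\hat h_{\mu\nu}=O(r^{-n-1/2})$. Since $\hat h$ tends to zero, the expansion of the Newtonian potential gives
$$\hat h_{\mu\nu}=c_{\mu\nu}r^{2-n}+O(r^{3/2-n}),$$
where the gradient of the remainder is $O(r^{1/2-n})$.

Next,
$$h_{\mu\nu}(x,0)-\hat h_{\mu\nu}(x)=-\int_0^\infty(\ell/z)^{n-1}\partial_yh_{\mu\nu}\,dy.$$
Since $h\in\mathcal X$, this difference and its gradient are $O(r^{-2-\delta}\log r)$. So $h_{\mu\nu}(x,0)$ has the same expansion as $\hat h_{\mu\nu}$.

On the brane, the equation $W^\mu=0$ and (8) give
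$$\partial_jh_{j\mu}-\tfrac12\partial_\mu(h_{\tau\tau}+h_{jj})=o(r^{1-n}).$$
Hence $c_{\tau j}=0$ and $c_{ij}=\frac12(c_{\tau\tau}+c_{kk})\delta_{ij}$. Writing $c_{\tau\tau}=-2m$, we find $c_{ij}=\frac{2m}{n-2}\delta_{ij}$. This is the expansion in part 3.

### 8.2 The mass

On $\rho\ge3$, let $H$ be $g$ minus the Euclidean metric. It satisfies the bounds defining $\mathcal X$, uniformly in $\ell$. Define
$$J^i=(\ell/z)^n\big(\partial_jH_{ij}-\partial_iH_{jj}-\partial_iH_{yy}\big),\qquad J^y=(\ell/z)^n\big(2\partial_iH_{iy}-\partial_yH_{jj}-nz^{-1}H_{yy}\big).$$

Let $E'$ be the linearization of $E$ at the Euclidean metric. Then $\operatorname{tr}E'-2E'_{\tau\tau}$ is the linearization of
$$\operatorname{Scal}_\Sigma+2nz^{-1}\Delta_\Sigma z-n(n+1)z^{-2}(|\nabla z|^2-1),$$
where $\Sigma=\{\tau=0\}$. Writing this out gives
$$\partial_iJ^i+\partial_yJ^y=(\ell/z)^n\big(\operatorname{tr}E'(H)-2E'(H)_{\tau\tau}\big).$$

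Since $E(g)=0$ on $\rho\ge3$, the structure (11) shows that the right side is $O\big((\ell/z)^n\rho^{-2}w_\delta^2\big)$. By (4) and (5), $J^y=O(\lambda\rho^{-2}w_\delta^2)$ on the brane.

For large $R_0\le\ell$, the integrals of these two errors over $\rho\ge R_0$ are at most $CR_0^{n-1-2a}=CR_0^{2-n}$, uniformly in $\ell$. We apply the divergence theorem between the hemisphere $\rho=R_0$ and the cylinder $r=R$.

*The cylinder.* As $R\to\infty$, the term $\partial_iH_{yy}$ does not contribute, by (8). The flux therefore tends to
$$\frac\ell{n-1}\lim_{R\to\infty}\int_{r=R}(\partial_j\hat h_{ij}-\partial_i\hat h_{jj})\frac{x^i}r=2|S^{n-1}|\,\ell m.$$

*The hemisphere.* Fix $R_0$ and let $\zeta\to0$. Then $J$ tends to the ADM integrand of the Tangherlini slice, plus the field $(-\partial_yH_{iy},\partial_iH_{iy})$. The latter has zero flux by Stokes' theorem, because $H_{iy}=0$ on $y=0$. The ADM flux through the hemisphere is $\frac n2|S^n|\,(1+O(R_0^{1-n}))$.

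Therefore
$$\limsup_{\zeta\to0}\Big|\,2|S^{n-1}|\,\ell m-\tfrac n2|S^n|\,\Big|\le CR_0^{2-n}.$$
Let $R_0\to\infty$ and restore $r_0$ by scaling. This gives the formula for $m$ and completes the proof of the theorem. ∎
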